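# Complex hyperbolic reflection lattices in every dimension up to 16

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Eisenstein–Picard modular group $PU(n,1;\mathbb Z[\omega])$ is generated by complex reflections for every $n\le 16$. The largest dimension previously known for a complex hyperbolic lattice generated by complex reflections was 13. The proof starts from height reduction in dimensions at most 3. It then raises the dimension using a volume criterion for the connectedness of a hyperplane arrangement.

## 1. Introduction

For which $n$ does $PU(n,1)$ contain a lattice generated by complex reflections?

The examples of Deligne–Mostow, Mostow and Thurston [DM, Mo, T] reach $n=9$, and Basak [Ba] found another in that dimension. Cubic threefolds give one with $n=10$ [ACT, LS]. Allcock's work on unimodular lattices reaches $n=7$ [A1], and in 2000 he used the Leech lattice to reach $n=13$ [A2]. Basak and McCammond [BM] report in November 2026 that 13 is still the record, and that Allcock's group is the only known example in that dimension. It is not known whether the dimension is bounded [Be].

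Let $E=\mathbb Z[\omega]$, where $\omega=e^{2\pi i/3}$. Let $M_{a,k}$ be the Hermitian $E$-lattice whose Gram matrix is diagonal, with $a$ entries $\pm1$ and $k$ entries $\pm2$, exactly one entry being negative. The position of the negative entry does not affect the isometry class.

**Theorem.** *Suppose that $a+k\ge3$ and $a+2k\le17$, or that $(a,k)=(2,0)$. Then the arithmetic lattice $PU(M_{a,k})\subset PU(a+k-1,1)$ is generated by complex reflections. In particular, $PU(n,1;E)=PU(M_{n+1,0})$ is generated by complex reflections for $1\le n\le16$.*

This gives the first examples in dimensions 14, 15 and 16, and, as far as I know, in dimensions 11 and 12. It also gives a second commensurability class in dimension 13. Indeed, in even rank the determinant modulo norms is a commensurability invariant, and it distinguishes $M_{13,1}$ (determinant 2) from Allcock's lattice (determinant $3^7$). We make no claim for $n\ge17$.

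**Method.** Basak's proof [Ba], following Conway [C] and Allcock, uses height reduction. A covering of Euclidean space by balls shows that reflections carry every root into a small explicit set. The coverings used in the highest known dimensions come from the Leech lattice.

We use height reduction in ranks at most 4, where the covering is elementary (§3). In higher rank we replace the covering by an averaged condition: an arrangement is connected if, on each of its hyperplanes, the other hyperplanes cut out a divisor of large enough volume (§4). Siegel's formula computes these volumes. Connectedness then passes transitivity on roots from hyperplane sections to the whole lattice (§§5–7). The idea of generating arithmetic groups by Lefschetz theorems appears in Chinburg–Stover [CS], building on Nori [N].

## 2. Lattices and roots

Put $\zeta=e^{\pi i/3}$ and $\theta=\sqrt{-3}=2\zeta-1$, so that $1-\zeta=\bar\zeta$. The trace $E\to\mathbb Z$ is onto, with kernel $\theta\mathbb Z$.

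Lattices are integral Hermitian $E$-lattices. Forms are linear in the second variable, and $v^2=\langle v,v\rangle$. *Lorentzian* means of signature $(n,1)$. We write $\det M$ for the absolute value of the Gram determinant, $M^*$ for the dual, and $M(b)$ for $M$ with its form multiplied by $b$. The lattices $I_n$ and $I_{n,1}$ are the diagonal unimodular ones. The lattice $H\cong I_{1,1}$ has Gram matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

A *short root* is a vector of norm 1, and a *long root* is a vector of norm 2. A long root $v$ is *split* if $\langle v,M\rangle=2E$. Otherwise $\langle v,M\rangle=E$. The reflection
$$s_{v,\xi}(x)=x-(1-\xi)\frac{\langle v,x\rangle}{v^2}\,v\qquad(\xi\in E^\times)$$
preserves $M$ if $v$ is short or split, or if $v$ is long and $\xi=-1$. Its *mirror* is $v^\perp$. The *section* of $M$ by a hyperplane $D=v^\perp$ is $M_D=M\cap v^\perp$.

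### Standard arithmetic facts

Let $u_p(M)$ be the rank of the unimodular Jordan component of $M_p=M\otimes\mathbb Z_p$. It drops by at most 2 on passing to a section. Local lattices are classified by the ranks of their Jordan components and, at 3, by the determinants of these components [J]. In particular, cancellation holds locally.

Let $M$ be Lorentzian of rank at least 2. The first two facts below follow from strong approximation and the fact that $E$ has class number one [Sh].

**(L1)** $M$ is determined by its localizations. A coset $\mu+M$ represents a positive number if it does so locally. Hence $M$ has a short root if $u_3\ge2$ and every $u_p\ge1$. This holds when $\det M\le2$, and when $\operatorname{rank}M\ge4$ and $\det M\le6$.

**(L2)** If every $u_p(M)\ge3$, then $U(M)$ is transitive on short roots and on non-split long roots. (Locally such a root spans a summand or, at 2, lies in a summand $H$. Cancellation gives local transitivity. The stabilizer has full determinant group, so strong approximation applies.)

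**(L3)** If $w,w'\in M^*$ span a positive definite plane, then
$$\det(M\cap w^\perp\cap w'^\perp)\le\det M\cdot w^2\,w'^2.$$
Indeed, the left side equals $\det M\cdot\det\Pi$, where $\Pi$ is the saturation of $Ew+Ew'$ in $M^*$.

For $M=M_{a,k}$, let $M^\sharp$ be $2M^*$ with the form halved. Then $M^\sharp\cong M_{k,a}$ and $U(M^\sharp)=U(M)$. The short roots of $M^\sharp$ are the split roots of $M$. The long roots of $M^\sharp$ are twice the norm 1 vectors of $M^*$. Local computation and (L1) give the following sections of $M$.

| Root | Section of $M_{a,k}$ |
|---|---|
| short in $M$, or split in $M^\sharp$ | $M_{a-1,k}$ |
| split in $M$ | $M_{a,k-1}$ |
| non-split in $M$ | $M_{a-2,k+1}$ |
| non-split in $M^\sharp$ | $\langle4\rangle\oplus M_{a,k-2}$ |

### Tame and linked lattices

Let $R(M)$ be generated by the reflections in short roots and the order 2 reflections in long roots. These reflections extend to any lattice containing $M$. For short roots, write $e\sim e'$ if they lie in one $R(M)$-orbit.

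- $M$ is **tame** if all its short roots are equivalent under $\sim$.
- $M$ is **linked** if the graph on its short roots, with an edge whenever $|\langle e,e'\rangle|\le1$, is connected.

The Theorem will follow quickly from the tameness of $M_{a,k}$.

If $v^2>0$, $z^2=0$ and $z\perp v$, then direct substitution gives
$$s_{v-\zeta^2z,\,\zeta}(v)=\zeta(v+z).\tag{1}$$

**Lemma 1.** *(a) A linked lattice is tame.*

*(b) If $e$ is short, $r$ is long and $|\langle r,e\rangle|=2$, then $e\sim s_{r,\zeta}(e)$.*

*Proof.* (a) Unit multiples of a short root are equivalent. Orthogonal short roots $e,e'$ are exchanged by $s_{e-e',-1}$. If $\langle e,e'\rangle=1$, then $e'=e+z$ with $z^2=0$ and $z\perp e$, so (1) applies.

(b) Scale $r$ so that $\langle r,e\rangle=2$. Then $e=r+x$ with $x\perp r$ and $x^2=-1$. For $\xi\in E^\times$, the vector $e_\xi=\xi r+x$ is a short root. Since $\langle e_{\zeta\xi},e_\xi\rangle=-\theta$, we have
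$$s_{e_{\zeta\xi},\bar\zeta}(e_\xi)=e_\xi+\zeta\theta\, e_{\zeta\xi}=\omega\, e_{\omega\xi},\qquad s_{r,-1}(e_\xi)=e_{-\xi}.$$
As $\omega$ and $-1$ generate $E^\times$, all the $e_\xi$ are equivalent. Finally, $s_{r,\zeta}(e)=e_\zeta$. ∎

## 3. Height reduction

The reduction step below is the Eisenstein version of the one in [Ba, §3]; see also [A1].

**Proposition 2.** *The lattices $M_{3,0}$, $M_{4,0}$, $M_{2,1}$, $M_{3,1}$ and $M_{1,2}$ are linked. The lattice $M_{2,0}=H$ is tame.*

*Proof.* Write each lattice as $P\oplus H(b)$. Either $b=1$ and $P$ is one of $0$, $I_1$, $I_2$, $\langle2\rangle$, $\langle1\rangle\oplus\langle2\rangle$, or $b=2$ and $P=\langle1\rangle$. The form is
$$\langle(x;m,y),(x';m',y')\rangle=\langle x,x'\rangle+b(\bar my'+\bar ym').$$
Call $|m|$ the *height*, and put $\rho=(0;0,1)$.

Up to units, the short roots of height one are the vectors $g=(x;1,y)$ with $x^2+b\operatorname{Tr}y=1$. For $b=1$ every $x\in P$ occurs, and for $b=2$ every $x\in E\setminus2E$ occurs. The closed unit balls about these points cover $P\otimes_E\mathbb C$. For $b=1$, this holds because $E$ has squared covering radius $1/3$. For $b=2$, it holds because every unit triangle of $E$ has a vertex outside $2E$.

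Let $l=(\lambda;m,*)$ be a short root with $|m|>1$. Choose $g$ with $(x-\lambda/m)^2\le1$, and set $q=\langle g,l/m\rangle$. Then
$$\operatorname{Re}q=\tfrac12\big(1+|m|^{-2}-(x-\lambda/m)^2\big)\in(0,1).$$
Adding $\theta$ to $y$ shifts $\operatorname{Im}q$ by $b\sqrt3$, so we may assume $|\operatorname{Im}q|\le\sqrt3$. Then $|q-\xi|<1$ for $\xi=\zeta$ or $\xi=\bar\zeta$. The height of $s_{g,\xi}(l)$ is $|m|\,|\xi-q|<|m|$.

Thus reflections in short roots of height one carry every short root to height at most one. The reflection $s_{g,\xi}$ preserves the graph component of $g$. For $P\neq0$, it therefore suffices to connect the short roots of height at most one.

*The case $b=2$.* Up to units, the short roots of height zero are the vectors $(1;0,y')$. They are mutually adjacent. Each $(x;1,y)$ is adjacent to one of them, because $x$ is congruent to a unit modulo 2.

*The case $b=1$, $P\ne0$.* Each short root of height zero is orthogonal to one of height one. For $g=(x;1,y)$ and $g'=(x';1,y')$ we have $\operatorname{Re}\langle g,g'\rangle=1-(x-x')^2/2$.

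- If $(x-x')^2=2$, one choice of $y'$ makes $g'$ adjacent to $g$.
- If $(x-x')^2=1$, two choices of $y'$ do so, and they differ by $\theta$.

This connects all short roots of height one when $P$ has a short root. When $P=Er$ with $r^2=2$, we also use the following path, in which consecutive roots are orthogonal:
$$(0;1,y),\quad(r;1,-\bar y),\quad(\zeta r;1,y-2\zeta),\quad(0;1,y-\theta).$$

*The case $P=0$.* There are no short roots of height zero. The vector $g+\bar\zeta\rho$ is a long root, and
$$s_{g+\bar\zeta\rho,-1}(g)=\zeta\,s_{g,\zeta}(g+\theta\rho).$$
So $g\sim g+\theta\rho$, and $H$ is tame. ∎

## 4. A volume criterion for connectedness

Let $M$ be Lorentzian, and let $B$ be its ball of negative lines. Let $\mathcal L$ be the tautological line bundle on $B$, with Chern form $\Omega$.

An *arrangement* is a set of rational hyperplanes of $B$ that consists of finitely many orbits under a finite-index subgroup $\Gamma\subset U(M)$. It is locally finite. We call it *connected* if its union is connected.

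For a $\Gamma$-invariant divisor $Z$ supported on an arrangement, with $\Gamma$ neat and $j=\dim B$, put
$$\deg Z=\int_{\Gamma\backslash Z}\Omega^{j-1}\Big/\int_{\Gamma\backslash B}\Omega^j .$$
This does not depend on $\Gamma$. For a member $D$ of an arrangement $\mathcal H$, let $S(D)$ be the degree, in the ball $D$, of the divisor $\sum_{D'\in\mathcal H\setminus\{D\}}D\cap D'$.

**Proposition 3.** *Suppose $\operatorname{rank}M\ge4$ and $S(D)>1$ for every $D\in\mathcal H$. Then $\mathcal H$ is connected.*

*Proof.* Take $\Gamma$ neat, and put $X=\Gamma\backslash B$ and $m=\dim X\ge3$. Let $Z\subset X$ be the image of $\mathcal H$. It is an algebraic divisor.

A power $\mathcal L^\ell$ embeds the Baily–Borel compactification of $X$ in projective space. The boundary is finite. So $m-2$ general hyperplanes cut out a smooth projective surface $\Sigma\subset X$, and $\pi_1(\Sigma)\to\pi_1(X)$ is onto [FL, Theorem 1.1]. Put $C=Z\cap\Sigma$. By Bertini's theorem, the components of $C$ are the curves $C_i=Z_i\cap\Sigma$, where the $Z_i$ are the components of $Z$.

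The normalization of $Z_i$ is a map $\nu:\Gamma_D\backslash D\to X$ for some $D\in\mathcal H$. Since $\Gamma$ is neat, $\Gamma_D$ fixes the normal vector of $D$, so the normal bundle of $\nu$ is $\mathcal L^{-1}$. Hence
$$\nu^*\mathcal O(Z)=\mathcal L^{-1}\otimes\mathcal O\Big(\sum_{D'\ne D}D\cap D'\Big).$$
Projective degrees of these ball quotients are computed by integrating powers of $\ell\Omega$ [Mu]. Therefore
$$C\cdot C_i=\ell^{m-2}\,(S(D)-1)\int_{\Gamma_D\backslash D}\Omega^{m-1}>0 .$$

Thus $\mathcal O(C)|_C$ is ample, and a multiple of $C$ is base-point free [Ha, III.4.2]. Since $C^2>0$, we obtain a morphism from $\Sigma$ to projective space with two-dimensional image, under which $C$ is the preimage of a hyperplane.

The connectedness theorem [FL, Theorem 2.1] applies to a morphism from a smooth irreducible projective variety whose image has dimension at least two. It says that the preimage of any hyperplane is connected, and that its fundamental group surjects onto that of the source. So $C$ is connected and $\pi_1(C)\to\pi_1(\Sigma)$ is onto.

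It follows that $Z$ is connected and that $\pi_1(Z)\to\pi_1(X)$ is onto. Hence the preimage of $Z$ in $B$ is connected. ∎

We use connectedness through the following immediate consequence.

**Gluing principle.** Let $\mathcal H$ be connected, and let $Y\subset M$ be a set with an equivalence relation. Then all elements of $Y$ are equivalent, provided that:

1. for each $D\in\mathcal H$, the elements of $Y\cap M_D$ are equivalent;
2. if $D,D'\in\mathcal H$ meet in $B$, then $Y\cap M_D\cap M_{D'}\neq\emptyset$;
3. every element of $Y$ is equivalent to one lying in some $M_D$.

### Computing degrees

Let $M$ have rank $j+1\ge3$. Let $\mu\in M^*$, and let $t>0$ satisfy $t\equiv\mu^2\pmod{\mathbb Z}$. The local densities are
$$\delta_p=\lim_{h\to\infty}p^{-h(2j+1)}\,\#\{x\in M/p^hM:(\mu+x)^2\equiv t \bmod p^h\}.$$
Siegel's formula gives
$$\deg\sum_{v\in\mu+M,\ v^2=t}v^\perp=\frac{6\alpha_j\,t^j}{\det M}\prod_p\delta_p,\qquad \alpha_j=\frac{(2\pi/\sqrt3)^{j+1}}{6\cdot j!}.\tag{2}$$
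The sum is over vectors. When $\mu=0$, each hyperplane is therefore counted six times.

To fix the constant, we recall the mean value form of the theorem [W]. Let $G=SU(j,1)$, and let $A$ be a bounded Borel subset of the quadric $v^2=t$. The average of $\#\big((\mu+M)\cap gA\big)$ over $g\in\Gamma\backslash G$ is $\lambda(A)\prod\delta_p$. Here $\lambda=dv/d(v^2)$, and $dv$ gives $M$ covolume one.

Take $A$ to be the set of $v$ whose mirror meets the disc of radius $\varrho$ in the first coordinate axis of $B$. In orthonormal coordinates, with $v_0$ the negative one, this means $|v_0|<\varrho|v_1|$. The average count is the required degree times the $\Omega$-area of the disc, and this area is asymptotic to $\varrho^2$ as $\varrho\to0$. On the other side,
$$\lambda(A)\sim\frac{1}{(\sqrt3/2)^{j+1}\det M}\cdot\pi\varrho^2\cdot\frac tj\cdot\frac{\pi^jt^{j-1}}{(j-1)!}.$$
This gives (2). As a check, the short and long mirrors of $I_{4,1}$ get degrees 4 and 75. These are the weights of the automorphic forms in [AF] that vanish on them.

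We need three estimates, all consequences of Hensel's lemma.

**(D1)** Suppose $M_p$ has an orthogonal summand generated by $y$, where $p\mid y^2$ and $\langle\mu,y\rangle$ is a unit. Then $\delta_p=1$. Indeed, modulo $p$ the norm is a nonconstant affine function of the $y$-coordinate.

**(D2)** Suppose $M_p$ has a unimodular summand $U$ of rank $m$, and fix the other coordinates. Then $\delta_p$ is at least the minimum, over the residues $s$ that arise, of
$$p^{1-2m}\,\#\{\text{nonsingular solutions of }x^2=s\text{ in }U/pU\}.$$
For $p\ne3$, put $\chi=\left(\frac{-3}{p}\right)$. The displayed number is
$$1-\chi^mp^{-m}\quad(s\ne0),\qquad(1-\chi^mp^{-m})(1+\chi^mp^{1-m})\quad(s=0).$$
So $\delta_p\ge1-p^{1-m}$. At $p=2$ we get:

- $\delta_2\ge27/32$ if $m\ge3$;
- $\delta_2\ge27/32$ if $m\ge2$, $\mu=0$ and $t=2$;
- $\delta_2=1-(-2)^{-u_2(M)}$ if $\mu=0$ and $t=1$.

**(D3)** For $p=3$, the count in (D2) reduces to counting nonzero vectors of given norm in a nondegenerate quadratic space over $\mathbb F_3$. This gives the lower bounds $\frac23,\frac{20}{27},\frac89,\frac{224}{243}$ for $m=3,4,5,6$, and $\frac{26}{27}$ for $m\ge7$.

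Suppose that at each odd prime either $M_p$ is unimodular or (D1) applies. Combining the estimates gives $\prod_{p\ne2}\delta_p\ge\eta_j$, where
$$\eta_2=0.60,\quad\eta_3=0.73,\quad\eta_4=0.88,\quad\eta_5=0.92,\quad\eta_j=0.96\ \ (j\ge6).$$

The values of $\alpha_j$, rounded down, are as follows.

| $j$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|
| $\alpha_j$ | 3.978 | 4.810 | 4.362 | 3.165 | 1.913 | 0.9916 | 0.4496 |

| $j$ | 9 | 10 | 11 | 12 | 13 | 14 | 15 |
|---|---|---|---|---|---|---|---|
| $10^3\alpha_j$ | 181.2 | 65.75 | 21.68 | 6.554 | 1.829 | 0.4739 | 0.1146 |

## 5. Connected arrangements

### Long mirrors

**Lemma 4.** *The mirrors of the long roots form a connected arrangement in each of the following lattices:*

*(a) $M_{a,k}$ with $a\ge2$, $a+k\ge5$ and $a+2k\le17$, provided $(a,k)\ne(3,7),(5,6)$;*

*(b) $\langle4\rangle\oplus M_{5,4}$;*

*(c) $\langle8\rangle\oplus M_{3,3}$.*

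*Proof.* Let the lattice $M$ have rank $j+2$ and determinant $2^\kappa$, and put $a=u_2(M)$. Let $v$ be a long root with section $M'$.

Suppose $v$ is non-split. Then $\det M'=2^{\kappa+1}$ and $u_2(M')=a-2$. We count two kinds of long roots $v'$ whose mirrors meet $v^\perp$.

- Those orthogonal to $v$ contribute at least $\eta_j\alpha_j2^{j-\kappa-1}\varepsilon$ to $S(v^\perp)$. Here $\varepsilon$ is the density $\delta_2$ for norm 2 in $M'$.
- Those with $\langle v,v'\rangle=1$ have distinct mirrors. They project bijectively onto the vectors of norm $3/2$ in a coset of $M'$. At 2, the root $v$ lies in a summand $H$, and (D1) applies to the complement of $v$ in $H$. These roots contribute at least $6\eta_j\alpha_j(3/2)^j2^{-\kappa-1}$.

Suppose $v$ is split. Then $\det M'=2^{\kappa-1}$ and $u_2(M')=a\ge2$. The orthogonal roots contribute at least $\frac{27}{32}\eta_j\alpha_j2^{j-\kappa+1}$.

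In both cases,
$$S(v^\perp)\ge\sigma:=\eta_j\alpha_j\,2^{j-\kappa-1}\min\Big\{\tfrac{27}8,\ \varepsilon+6\big(\tfrac34\big)^j\Big\}.$$

If $a\ge4$, then $\varepsilon\ge27/32$. If $M=M_{a,k}$ with $a=2$ or $3$, then every long root of $M'$ is a short root of $M'^\sharp$. This gives $\varepsilon=2^{5-2a}(1-(-2)^{-k-1})$. So $\varepsilon\ge3/2$ for $a=2$, and $\varepsilon\ge3/8$ for $a=3$.

The next table covers (a). For $j\le7$ the worst case is $a=2$. For $j\ge8$ we have $a\ge4$.

| $j$ | 3–6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 | 14 | 15 |
|---|---|---|---|---|---|---|---|---|---|---|
| $\kappa\le$ | $j$ | 7 | 6 | 5 | 5 | 4 | 3 | 2 | 1 | 0 |
| $\sigma>$ | 2.3 | 1.09 | 1.24 | 1.80 | 1.19 | 1.46 | 1.66 | 1.77 | 1.77 | 1.66 |

Case (b) has $j=8$, $\kappa=6$ and $a=5$, so $\sigma>1.24$. Case (c) has $j=5$ and $\kappa=6$, and $\varepsilon\ge0$ gives $\sigma>1.03$. Now apply Proposition 3. ∎

### A second family of arrangements

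Define Lorentzian lattices of rank $N$ by
$$A(N,c)=I_{N-2,1}\oplus\langle c\rangle\quad(c>0),\qquad A(N,c)=I_{N-1}\oplus\langle c\rangle\quad(c<0).$$
For $d=2,4,5$ we have $A(N,d)\cong A(N,-d)$, because $\langle-1\rangle\oplus\langle d\rangle$ contains the short root $(1,1)$, $(\theta,1)$ or $(2,1)$ respectively.

Let $e,u$ be basis vectors of norms $1,c$, and put $w=e+u/c$. Then $w$ is a dual vector of norm $(c+1)/c$. Its section is $A(N-1,c+1)$, with $e-u$ as the new basis vector.

**Lemma 5.** *Let $J=P\oplus A(N,c)$, with $P$, $N$, $c$ as in the table below. Let $\Gamma$ be a group commensurable with $U(J)$ that contains the order 2 reflections in the long roots of $J$. Then the $\Gamma$-orbit of $w^\perp$ is connected.*

*Proof.* Let $J$ have rank $j+2$. If $r$ is a long root with $\langle w,r\rangle=1$, then $s_{r,-1}(w)=w-r$. Different roots $r$ give different hyperplanes $(w-r)^\perp$, because $\langle w,w-r\rangle=1/c$ is nonzero and independent of $r$.

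These roots project bijectively onto the vectors of norm
$$t=2-\frac1{w^2}=\frac{c+2}{c+1}>0$$
in the coset $(e-u)/(c+1)+(J\cap w^\perp)$. At primes dividing $c+1$, (D1) applies with $y=e-u$. By (2),
$$S(w^\perp)\ge\frac{6\,\eta_j\,\alpha_j\,t^j}{|c+1|\det P}\times\begin{cases}1&c\text{ odd},\\27/32&c\text{ even}.\end{cases}$$

| $P$ | $(N,c)$ | Respective lower bounds for $S$ |
|---|---|---|
| $0$ | $(9,2),\ (8,3),\ (7,4)$ | 12, 10, 7 |
| $0$ | $(8,2),\ (7,3),\ (8,4)$ | 17, 13, 5 |
| $0$ | $(7,-5),\ (6,-4),\ (5,-3)$ | 1.03, 1.2, 1.3 |
| $0$ | $(6,-5),\ (5,-4),\ (4,-3)$ | 1.8, 1.7, 1.7 |
| $I_3(2)$ | $(7,1),\ (6,2),\ (5,3)$ | 4, 1.5, 1.3 |

Now apply Proposition 3. ∎

### The two cases omitted from Lemma 4

**Lemma 6.** *The long mirrors of $M_{5,6}$ form a connected arrangement, and so do those of $M_{3,7}$.*

*Proof.* We apply the gluing principle to long roots. Two of them count as equivalent when their mirrors lie in one component of the union of all long mirrors.

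For $M_{5,6}$, let $\mathcal H$ consist of the long mirrors of $M_{5,6}^\sharp\cong M_{6,5}$. It is connected by Lemma 4(a). The sections are $M_{4,6}$ and $\langle4\rangle\oplus M_{5,4}$, so condition 1 holds by Lemma 4(a),(b).

For $M_{3,7}$, put $K_c=I_3\oplus A(8-c,c)(2)$ for $1\le c\le4$. Then $K_1=M_{3,7}$. The lattice $K_4=\langle8\rangle\oplus M_{3,3}$ has connected long mirrors by Lemma 4(c). We treat $K_3$, $K_2$ and $K_1$ in turn.

The lattice $J=I_3(2)\oplus A(8-c,c)$ is the sublattice $2I_3\oplus A(8-c,c)(2)$ of $K_c$ with its form halved. Viewed in $K_c$, the long roots of $J$ have norm 4, and their inner products with $K_c$ lie in $2E$. So their order 2 reflections preserve $K_c$. By Lemma 5, the $U(K_c)$-orbit $\mathcal H$ of $w^\perp$ is connected. Its sections are copies of $K_{c+1}$, which gives condition 1.

It remains to check conditions 2 and 3 for $M_{5,6}$, $K_1$, $K_2$ and $K_3$.

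*Condition 2.* In each case $\mathcal H$ is defined by dual vectors of norm at most 1. For $K_c$, these are the images of $w/2$, of norm $(c+1)/(2c)$. Let $K$ be the intersection of two sections whose hyperplanes meet. It has rank at least 6, and $\det K\le128$ by (L3). Also $u_p(K)\ge7-4=3$ for odd $p$.

At 2, either $u_2(K)\ge2$ or $K\otimes\mathbb Z_2$ has a summand $\langle2\rangle$, since otherwise $4^5$ would divide $\det K$. So $K$ represents 2 locally everywhere, and it has a long root by (L1).

*Condition 3.* By (L2), the non-split roots form one orbit. Some non-split root lies in a section, so each of them does. The complement of a split root contains $I_2$ by (L1), so every split root is orthogonal to a non-split root. ∎

## 6. Linked lattices

**Proposition 7.** *The lattices $M_{k,1}$ for $3\le k\le8$, and $M_{k,2}$ for $2\le k\le7$, are linked.*

*Proof.* Throughout, we apply the gluing principle to short roots, with the graph components as equivalence classes.

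**Step 1: $M_{4,1}$, $M_{5,1}$, $M_{6,1}$ and $M_{2,2}$.** Distinct short mirrors that meet are orthogonal. So it suffices to show that the short mirrors form a connected arrangement.

For $M_{k,1}$ with $k=4,5,6$, the section is $M_{k-1,1}$, and
$$S\ge\tfrac12\cdot\tfrac{15}{16}\,\eta_{k-1}\alpha_{k-1}>1.3.$$
For $M_{2,2}$ the section is $M_{1,2}$. There $\delta_2=3/2$, $\delta_3=4/3$ and $\prod_{p\ge5}\delta_p>0.91$, so $S>1.8$. Proposition 3 applies in all four cases.

**Step 2: the lattices $A(N,c)$.** Consider the following chains of sections:
$$\begin{aligned}
&A(9,2)\supset A(8,3)\supset A(7,4)\supset A(6,5)\cong A(6,-5)\supset A(5,-4)\supset A(4,-3)\supset A(3,-2),\\
&A(8,2)\supset A(7,3)\supset A(6,4)\cong A(6,-4)\supset A(5,-3)\supset A(4,-2),\\
&A(8,4)\supset A(7,5)\cong A(7,-5)\supset A(6,-4).
\end{aligned}$$
The lattices $A(3,-2)=M_{2,1}$ and $A(4,-2)=M_{3,1}$ are linked by Proposition 2. We work from right to left. At each step, the $U(A(N,c))$-orbit of $w^\perp$ is connected by Lemma 5.

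Condition 1 holds by the previous step, and condition 3 holds by (L2). For condition 2, the intersection of two sections has rank $N-2$. By (L3), its determinant is at most $(c+1)^2/|c|$. For $c=-3,-4$, the determinant is therefore at most 2. In the other cases it is at most 6, and the rank is at least 4. So the intersection has a short root by (L1).

Hence every lattice in the chains is linked. This includes $M_{8,1}=A(9,2)$, $M_{7,1}=A(8,2)$, and $A(N,4)$ for $5\le N\le8$.

**Step 3: $M_{3,2}$.** Let $\mathcal H$ consist of the mirrors of the short roots and the split roots. The sections are $M_{2,2}$ and $M_{3,1}$, and both are linked.

On a section $M_{3,1}$, the short mirrors alone give $S>1.3$, as in Step 1. On a section $M_{2,2}\cong M_{2,2}^\sharp$, the two kinds of mirror contribute equally, so
$$S\ge2\cdot\tfrac14\cdot\tfrac34\,\eta_3\alpha_3>1.3.$$
Thus $\mathcal H$ is connected. Distinct members that meet are orthogonal. The intersections are therefore $M_{1,2}$, $M_{2,1}$ or $M_{3,0}$, and each has a short root. Every short root is orthogonal to another, which gives condition 3.

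**Step 4: $M_{k,2}$ for $4\le k\le7$.** Use induction on $k$. Let $\mathcal H$ consist of the long mirrors of $M_{k,2}^\sharp\cong M_{2,k}$. It is connected by Lemma 4.

The sections are $M_{k-1,2}$ and $\langle4\rangle\oplus M_{k,0}=A(k+1,4)$, and both are linked. The intersections have rank $k\ge4$, and determinant at most 4 by (L3). So they have short roots. Condition 3 holds as in Step 3, because $\mathcal H$ contains the short mirrors. ∎

## 7. Proof of the Theorem

**Proposition 8.** *If $a\ge1$, $a+k\ge3$ and $a+2k\le17$, then $M=M_{a,k}$ is tame.*

*Proof.* Use induction on the rank $a+k$. Proposition 2 and Lemma 1(a) cover rank 3, and rank 4 with $a\ge3$. Two cases remain.

**Case A: $a\le2$ and $a+k\ge4$.** For a split root $f$ we have $M=Ef\oplus M'$, where $M'\cong M_{a,k-1}$ is tame by induction. Let $[f]$ be the $R(M)$-orbit that contains the short roots of $M'$. Every short root is orthogonal to some split root. So it suffices to show that $[f]$ does not depend on $f$.

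The split roots are the short roots of $M^\sharp\cong M_{k,a}$, which is linked by Proposition 7. We therefore need only compare split roots $f,f'$ that are adjacent in the graph of $M^\sharp$.

If $f\perp f'$, their common complement $M_{a,k-2}$ has a short root. So $[f]=[f']$.

Otherwise, after scaling $f'$ by a unit, either $f'=f$ or $f'=f+\lambda z$. Here $\lambda\in E$, and $z\perp f$ is a primitive null vector of $M^\sharp$. The units generate $E$ additively, so it suffices to treat $f'=f+z$.

We first find a short root $e\in M'$ with $\langle z,e\rangle=2$. The vector $z/2$ is primitive in $M'^*$. The vectors of odd norm span $M'$, because $a\ge1$. So some $e_0\in M'$ of odd norm has $\langle z/2,e_0\rangle\notin2E$. Multiplying by a unit and adding an element of $2M'$, we arrange that $\langle z,e_0\rangle=2$. Adding $yz$ to $e_0$ changes its norm by $2\operatorname{Tr}y$, so a suitable $y\in E$ gives $e$.

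Now $r=f-\zeta^2z$ is a split root, and $|\langle r,e\rangle|=2$. By (1), the reflection $s_{r,\zeta}$ sends $f$ to $\zeta f'$. Hence $s_{r,\zeta}(e)$ is a short root orthogonal to $f'$. It is equivalent to $e$ by Lemma 1(b). So $[f]=[f']$.

**Case B: $a\ge3$ and $a+k\ge5$.** For a long root $v$, the section is $M_{a-2,k+1}$ or $M_{a,k-1}$, which is tame by induction. Let $[v]$ be the $R(M)$-orbit that contains its short roots. Every short root is orthogonal to a long root, and the long mirrors are connected by Lemmas 4 and 6. So it suffices to show that $[v]=[v']$ when the two mirrors are distinct and meet. This holds if $K=M\cap v^\perp\cap v'^\perp$ has a short root.

Suppose $\langle v,v'\rangle\ne0$. Then the Gram determinant of $v,v'$ is 3 or 1. Hence $u_2(K)=a-2\ge1$, and $u_p(K)\ge a+k-3\ge2$ for odd $p$. So $K$ has a short root by (L1).

Suppose $v\perp v'$. Applying the table of sections twice gives $K\cong M_{a',k'}$ with $a'\in\{a,a-2,a-4\}$. This lattice has a short root unless $a=4$ and $a'=0$.

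In that remaining case, $v$ and $v'$ lie in two orthogonal summands $H$ of $M\otimes\mathbb Z_2$. The vectors $r\in M$ with $\langle v,r\rangle=\langle v',r\rangle=1$ project onto a coset of $K$. Such an $r$ is a long root exactly when its projection has norm 1.

The coset represents 1 at the prime 2 by (D1). It does so at each odd prime because $K$ is unimodular there and has rank at least 3. By (L1), a long root $r$ of this kind exists. The non-orthogonal case now gives $[v]=[r]=[v']$. ∎

*Proof of the Theorem.* Call $M$ *good* if $U(M)$ is generated by scalars and by reflections in positive vectors.

Suppose $M$ is tame, $e$ is a short root, and $M'=M\cap e^\perp$ is good. Since $M=Ee\oplus M'$, tameness gives $U(M)=R(M)\,U(M')$. Reflections of $M'$ extend to reflections of $M$. The scalar $\xi$ on $M'$ extends to $\xi\,s_{e,\bar\xi}$. So $M$ is good.

The lattice $M_{1,0}=\langle-1\rangle$ is good. Propositions 2 and 8 then show successively that $M_{a,0}$ is good for every $a\le17$. By rescaling, so is $M_{0,k}$. Raising $a$ by means of Proposition 8 gives all the stated cases with $k\ge2$. Finally, $M_{2,1}\cong M_{1,2}^\sharp$ is good, and raising $a$ gives the cases with $k=1$. Passing to $PU(M)$ removes the scalars. ∎
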